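# A Boutot theorem for log canonical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a pure subring of a ring of log canonical type is of log canonical type, answering a question of Zhuang. The same theorem shows that GIT quotients of log Calabi–Yau varieties are log Calabi–Yau. The general statement uses the existence of good minimal models, which we quote from a 2026 preprint. Two main cases are proved without it: $\mathbb Q$-Gorenstein pure subrings, and rings of invariants of reductive groups. The second case answers a question of Braun, Greb, Langlois and Moraga.

## 1. Introduction

Varieties are irreducible and quasi-projective over $\mathbb C$, and divisors have rational coefficients. Let $X$ be normal and let $\Gamma\ge0$ be a divisor on $X$. The pair $(X,\Gamma)$ is of *lc type* if, Zariski locally, there is $\Delta\ge\Gamma$ such that $(X,\Delta)$ is log canonical (lc).

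Kollár and Kovács [KK] proved that lc singularities are Du Bois, and Fujino and Liu [FL] extended this to quasi-log canonical pairs. Their proof uses Kovács's principle that the Du Bois property descends along suitably split maps. The natural stronger question is whether log canonicity itself descends. It has been posed in two forms.

* Is a reductive quotient of a singularity of lc type again of lc type? [BGLM, Question 8.5]
* Is a pure subring of a ring of lc type again of lc type, and does the same hold for pairs? [Zh, Questions 2.11 and 2.13]

### Previously known results

Rational singularities descend to pure subrings by Boutot [Bo]. Du Bois singularities descend by Kovács [Kv] in the split case and by Godfrey–Murayama [GM] in general.

For klt type, descent is due to Schoutens [Sc] for $\mathbb Q$-Gorenstein rings, to Braun–Greb–Langlois–Moraga [BGLM] for reductive quotients, to Zhuang [Zh] in general, and to Takagi–Yamaguchi [TY] for pairs. Ajit and Apsley [AA] recently gave a proof of Zhuang's theorem by reduction modulo $p$.

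For a pure morphism $Y\to X$ of affine varieties with $Y$ of lc type, the best results I know give that $X$ is lc in the following cases.

* $K_X$ is Cartier [GM].
* $K_X$ is $\mathbb Q$-Cartier, and either $Y$ has a boundary with no non-klt centre dominating $X$, or the non-klt-type locus of $Y$ has dimension at most one [TY].
* $X$ and $Y$ are $\mathbb Q$-Gorenstein and the weak ordinarity conjecture holds [Ya].

In a different direction, lc singularities descend along *projective* log Calabi–Yau fibrations, by the b-semiampleness theorem of Bakker–Filipazzi–Mauri–Tsimerman [BFMT].

### New results

A *section of degree $m\geq1$* on a normal variety $X$ will mean a nonzero rational section $s$ of $\mathcal O_X(-mK_X)$. This notion depends only on the function field. So $\operatorname{ord}_E s$ is defined for every prime divisor $E$ on every normal birational model of $X$, whether or not $E$ has a centre on $X$. We call $s$ *lc* if $\operatorname{ord}_E s\le m$ for all such $E$.

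We say that $(X,\Gamma)$ is of *CY type* if there is an lc section $s$, of some degree $m$, with $\operatorname{div}_X s\ge m\Gamma$. For affine $X$, this is equivalent to lc type (Lemma 2.2). For projective $X$, it says that there is an lc pair $(X,\Delta)$ with $\Delta\ge\Gamma$ and $K_X+\Delta\sim_{\mathbb Q}0$. The property passes to open subsets.

We call a dominant morphism $f:Y\to X$ *pure* if $\mathcal O_X$ is a direct summand of every coherent subsheaf of $f_*\mathcal O_Y$ that contains it. For affine varieties this is the usual purity of the ring extension [HR2, Corollary 5.3].

Let $f^\flat\Gamma$ be the part of the pullback of $\Gamma$ supported on those prime divisors of $Y$ that dominate divisors of $X$. It is at most the cycle-theoretic pullback used in [Zh].

**Theorem A.** *Let $f:Y\to X$ be a pure morphism of normal varieties and let $\Gamma\ge0$ be a divisor on $X$. If $(Y,f^\flat\Gamma)$ is of CY type, then so is $(X,\Gamma)$.*

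**Corollary.**

1. *Let $R\subset S$ be a pure extension of finitely generated $\mathbb C$-domains. If $\operatorname{Spec}S$ is of lc type, then so is $\operatorname{Spec}R$. The same holds for pairs.*
2. *Let $(Y,\Delta)$ be a projective lc pair with $K_Y+\Delta\sim_{\mathbb Q}0$. Let $X$ be a projective good quotient of an open subset of $Y$ by a reductive group, which need not preserve $\Delta$. Then there is an lc pair $(X,\Delta_X)$ with $K_X+\Delta_X\sim_{\mathbb Q}0$.*

Indeed, a pure subring of a normal domain is normal [HR1, Proposition 6.15], and a good quotient is pure by the Reynolds operator.

**Dependence on recent work.** The proof of Theorem A uses the existence of good minimal models for projective lc pairs, once, in dimension $2\dim Y-\dim X$. We quote this from the preprint [OAI] and do not reprove it. A reader who prefers not to rely on that preprint should read Theorem A and the Corollary as conditional on statement (M) below. The next two theorems do not use it.

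**Theorem B.** *Let $f:Y\to X$ be a pure morphism of normal affine varieties, let $\Gamma\geq 0$, and suppose that $(Y,f^\flat\Gamma)$ is of lc type. If $K_X+\Gamma$ is $\mathbb Q$-Cartier, then $(X,\Gamma)$ is lc. More generally, $(X,\Gamma)$ is of lc type if the algebra $\bigoplus_{k\ge0}H^0(X,\lfloor -k(K_X+\Gamma)\rfloor)$ is finitely generated.*

**Theorem C.** *If a reductive group $G$ acts on an affine variety $Y$ of lc type, then $Y/\!/G$ is of lc type.*

Theorem B uses no minimal model program. Theorem C uses [BFMT].

### The method

Zhuang's proof in the klt case rests on finite generation of the anticanonical algebra, which fails for singularities of lc type [Zh, Example 2.12]. We instead construct sections of $-mf^*(K_X+\Gamma)$ with controlled orders of vanishing, and project them to $X$ using purity.

A version of Viehweg's fibre product trick [Vi], combined with Kollár's global generation argument [Ko], produces such sections up to a bounded error. This proves Theorem B.

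To remove the error, we use the following observation. If $K_Y+\Delta\sim_{\mathbb Q}0$, then the log canonical class of $Y\times_XY$ is formally the pullback of $-K_X$. A good minimal model of a suitable pair on the fibre square therefore gives exact anticanonical sections.

## 2. Preliminaries

We use the following results. A *boundary* has coefficients in $[0,1]$, and snc means simple normal crossing.

**(T) Toroidalization** [ADK, Theorem 1.1]. Let $\bar Y\to\bar X$ be a surjective morphism of projective varieties and let $Z\subsetneq\bar Y$ be closed. There are smooth projective modifications $Y'\to\bar Y$ and $X'\to\bar X$, with reduced snc divisors $H$ and $B$, such that the induced map $(Y',H)\to(X',B)$ is a toroidal morphism. Moreover, $Y'\setminus H$ maps isomorphically onto an open subset of $\bar Y\setminus Z$.

**(V) Vanishing** (Ambro [Am], Fujino [Fu, Theorem 6.3]). Let $h:W\to X'$ be a morphism of projective varieties with $W$ smooth. Let $\Theta$ be a boundary on $W$ with snc support, and let $A$ be ample on $X'$. If $L$ is Cartier and $L\sim_{\mathbb Q}K_W+\Theta+h^*A$, then $H^i(X',h_*\mathcal O_W(L))=0$ for $i>0$.

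**(M) Good minimal models** [OAI, §§1–2]. Let $W$ be smooth and projective, and let $\Theta$ be a boundary with snc support such that $K_W+\Theta$ is pseudo-effective. Then $(W,\Theta)$ has a good log minimal model. In particular, there are birational morphisms $\rho:W'\to W$ and $q:W'\to W_0$ of projective varieties, with $W'$ smooth and $W_0$ normal, such that
$$\rho^*(K_W+\Theta)=q^*L_0+F.$$
Here $L_0$ is semiample, and $F$ is effective and $q$-exceptional.

**(S) Projective fibrations.** Let $Z\to X$ be a projective surjective morphism of normal varieties with connected fibres. If $(Z,\Delta_Z)$ is lc and $K_Z+\Delta_Z\sim_{\mathbb Q}0$, then $X$ is of lc type. This is the standard consequence of b-semiampleness [BFMT, Theorem 1.5], obtained by taking a general member of the moduli part in the canonical bundle formula.

If $s$ has degree $m$ and $E$ has a centre on $X$, then the log discrepancy of $(X,\frac1m\operatorname{div}_Xs)$ at $E$ is $1-\frac1m\operatorname{ord}_Es$. The next two lemmas are Bertini arguments of the kind used in [dFH].

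**Lemma 2.1.** *Let $s_1,\dots,s_l$ be sections of degree $m$. If $\min_i\operatorname{ord}_Es_i\le m$ for every $E$, then a general $\mathbb C$-linear combination of the $s_i$ is lc.*

*Proof.* Choose a smooth projective model on which $F=\sum_E(\min_i\operatorname{ord}_Es_i)E$ has snc support and the divisors $\operatorname{div}s_i-F$ have no common point. For a general combination $s$, we have $\operatorname{div}s=F+S$ with $S$ smooth and transverse to $F$. So $\frac1m\operatorname{div}s$ has snc support and coefficients at most $1$. Hence $s$ is lc. ∎

The proof uses the hypothesis only for the divisors on the chosen model.

**Lemma 2.2.** *For $X$ normal and affine, the following are equivalent.*

1. *$(X,\Gamma)$ is of lc type.*
2. *There are sections $s_1,\dots,s_l$ of one degree $m$, with $\operatorname{div}_Xs_i\ge m\Gamma$, such that $\min_i\operatorname{ord}_Es_i\le m$ for every $E$ with a centre on $X$.*
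3. *$(X,\Gamma)$ is of CY type.*

*Proof.* Clearly (3) implies (1).

Assume (1). Cover $X$ by finitely many principal open sets $\{a_i\neq0\}$ carrying lc boundaries $\Delta_i\ge\Gamma$ with $m(K_X+\Delta_i)\sim0$. Choose $s_i$ with divisor $m\Delta_i$ on $\{a_i\ne0\}$, and multiply it by a high power of $a_i$. This gives (2).

Assume (2). Let $x_0=1,x_1,\dots,x_r$ generate the algebra $\mathcal O(X)$. Choose a smooth projective model that resolves the two linear systems spanned by the $s_i$ and by the $x_j$. We may assume that their fixed parts $F_s$ and $F_x$ are supported on one snc divisor. The coefficient of $F_x$ at $E$ is zero if $E$ has a centre on $X$, and negative otherwise.

The system spanned by the sections $s_ix_j^n$ is resolved on the same model, with fixed part $F_s+nF_x$. For $n\gg0$, all its coefficients are at most $m$. The proof of Lemma 2.1 now gives (3). ∎

## 3. A toroidal model and its fibre powers

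In Sections 3–6, $f:Y\to X$ and $\Gamma$ are as in Theorem A, and $d=\dim X\geq 1$. Fix an lc section $\theta$ on $Y$, of degree $m_0$, such that
$$\Delta:=\tfrac1{m_0}\operatorname{div}_Y\theta\ge f^\flat\Gamma .$$

### The model

Extend $f$ to a morphism $\bar Y\to\bar X$ of normal projective compactifications. Apply (T) with $Z$ containing $\bar Y\setminus Y$, $\operatorname{Sing}Y$ and $\operatorname{Supp}\Delta$. We obtain $g:(Y',H)\to(X',B)$ such that $H$ contains both $g^{-1}(B)$ and the support of $\operatorname{div}_{Y'}\theta$. Since $g$ is toroidal and dominant,
$$g^*\Omega^1_{X'}(\log B)\to\Omega^1_{Y'}(\log H)\ \text{ is the inclusion of a subbundle.}\tag{1}$$

By (1), every component of $H$ not contained in $g^{-1}(B)$ dominates $X'$. Call these components *horizontal*. Property (1) survives the deletion of horizontal components from $H$, because the pulled back forms have no poles along them. We delete all horizontal components along which $\theta$ has order zero. Let $H^{\rm hor}$ be the sum of the remaining ones.

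Choose a smooth open set $U\subset X$, with complement of codimension at least two, such that $X'\to\bar X$ is an isomorphism over $U$ and $\Delta\ge f^*\Gamma$ on $f^{-1}(U)$.

Next choose an open set $V\subset f^{-1}(U)$, with complement of codimension at least two in $f^{-1}(U)$, such that $Y'\to\bar Y$ is an isomorphism over $V$ and $H|_V$ is smooth. We regard $U$ and $V$ also as open subsets of $X'$ and $Y'$.

### The divisors

Fix a nonzero rational $d$-form $\omega$ on $X$, and put
$$D=\operatorname{div}_X\omega+\Gamma,\qquad \Lambda=\operatorname{div}_{X'}\omega+B,\qquad N=H-\tfrac1{m_0}\operatorname{div}_{Y'}\theta .$$
Then $D$ represents $K_X+\Gamma$, the Cartier divisor $\Lambda$ represents $K_{X'}+B$, and $N\sim_{\mathbb Q}K_{Y'}+H$. Since $(X',B)$ is lc, every prime divisor $E$ over $X'$ satisfies
$$\operatorname{ord}_E\Lambda\le1+\operatorname{ord}_E\omega ,\tag{2}$$
where the left side is the coefficient of the pullback of $\Lambda$.

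The divisor $N$ is supported on $H$, and it is effective because $\theta$ is lc. On $V$ we have $N=H-\Delta$. By the deletion above, every horizontal component of $H$ that meets $V$ has coefficient less than $1$ in $N$. Let $N_0$ be obtained from $N$ by removing these components, and put
$$M=N_0-g^*\Lambda .$$
We claim that
$$M\le-g^*D\quad\text{on }V.\tag{3}$$
Along a horizontal component of $H$ meeting $V$, both sides have coefficient zero. Along any other prime divisor of $V$, the coefficient of $M+g^*D$ equals that of $(H-g^*B)-(\Delta-g^*\Gamma)$, which is at most zero. This proves (3).

### Fibre powers

For $k\ge1$, let $Y_k$ be the normalization of the component of the $k$-fold fibre product $Y'\times_{X'}\dots\times_{X'}Y'$ that contains the diagonal. This component is unique, since $g$ is generically smooth. There are natural morphisms
$$p_i:Y_k\to Y',\qquad g_k:Y_k\to X',\qquad \delta:Y'\to Y_k,$$
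with $p_i\delta=\mathrm{id}$. Put $H_k=(\sum_ip_i^*H)_{\rm red}$.

**Lemma 3.1.** *The pair $(Y_k,H_k)$ is lc, $Y_k\setminus H_k$ is smooth, and*
$$K_{Y_k}+H_k\sim\sum_ip_i^*(K_{Y'}+H)-(k-1)g_k^*(K_{X'}+B),\tag{4}$$
$$H_k=(g_k^*B)_{\rm red}+\sum_ip_i^*H^{\rm hor}.\tag{5}$$

*Proof.* We use basic logarithmic geometry [Ka]. By (1), $g$ is log smooth for the divisorial log structures. The $k$-fold fibre product in the category of fine saturated log schemes is finite over the ordinary one. It is log smooth over $X'$, hence over $\mathbb C$. So it is a disjoint union of toroidal embeddings, whose dense interior is the fibre power of $Y'\setminus H$. Thus $(Y_k,H_k)$ is one of its connected components, which gives the first two assertions.

The sheaf of relative log differentials of $Y_k$ over $X'$ is the direct sum of the pullbacks of that of $Y'$. Taking determinants gives (4).

The same argument applies with $H-H^{\rm hor}=(g^*B)_{\rm red}$ in place of $H$. The variety $Y_k$ is unchanged, and its boundary becomes $(g_k^*B)_{\rm red}$. The two isomorphisms underlying (4) come from the same identification of rational differential forms. Comparing them gives the equality of divisors (5). ∎

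Let $\mu:W_k\to Y_k$ be a projective log resolution that is an isomorphism outside $H_k$. Let $\Sigma_k$ be the reduced preimage of $H_k$, and put $h_k=g_k\mu$. Define
$$N_k=\mu^*\sum_ip_i^*N+\bigl(K_{W_k}+\Sigma_k-\mu^*(K_{Y_k}+H_k)\bigr).$$
The term in brackets is effective and $\mu$-exceptional. So $N_k$ is effective and supported on $\Sigma_k$, and (4) gives
$$K_{W_k}+\Sigma_k\sim_{\mathbb Q}N_k-(k-1)h_k^*\Lambda.\tag{6}$$

**Restriction to the diagonal.** We will use the following remark twice. Let $\Phi$ be a $\mathbb Q$-Cartier divisor on an open subset $O\subset Y_k$. Suppose that the generic point of $\delta(Y')$ lies in $O\setminus\operatorname{Supp}\Phi$. If $\operatorname{div}u+\Phi\ge0$ on $O$, then $u$ is regular at that point. Moreover, either $\delta^*u=0$ or $\operatorname{div}\delta^*u+\delta^*\Phi\ge0$ on $\delta^{-1}(O)$. To see this, restrict the regular function $u^n\varphi$, where $n\Phi$ is Cartier with local equation $\varphi$.

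## 4. Sections with a bounded error

**Proposition 4.1.** *There is a Cartier divisor $C$ on $X'$ with the following property. For every $k\ge1$ there are finitely many $t_j\in\mathbb C(Y)^*$ such that:*

1. *$\operatorname{div}t_j+kM+g^*C\ge0$ on $Y'$;*
2. *for every point $x\in X'$, a local equation of $k\Lambda-C$ at $x$ lies in $\sum_j\mathcal O_{X',x}\,t_j$.*

*Proof.* Let $A$ be very ample on $X'$ and put $C=\Lambda+(d+1)A$. By (6),
$$L:=\lfloor N_k\rfloor-(k-1)h_k^*\Lambda\sim_{\mathbb Q}K_{W_k}+\bigl(\Sigma_k-\{N_k\}\bigr),$$
and $\Sigma_k-\{N_k\}$ is a boundary with snc support. By (V) and Castelnuovo–Mumford regularity, the sheaf
$$h_{k*}\mathcal O(L)\otimes\mathcal O_{X'}((d+1)A)=h_{k*}\mathcal O(\lfloor N_k\rfloor)\otimes\mathcal O_{X'}(C-k\Lambda)$$
is globally generated. It contains $\mathcal O_{X'}(C-k\Lambda)$, because $N_k\ge0$.

Let $u_j\in\mathbb C(Y_k)$ be a basis of its global sections. A local equation $\varphi$ of $k\Lambda-C$ at $x$ can then be written as
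$$\varphi=\sum_jc_ju_j,\qquad c_j\in\mathcal O_{X',x}.\tag{7}$$
On $Y_k$ we have
$$\operatorname{div}u_j+\sum_ip_i^*N+g_k^*(C-k\Lambda)\ge0.\tag{8}$$

Inequality (8) remains true with $N_0$ in place of $N$. Indeed, let $S$ be a component of $\sum_ip_i^*(N-N_0)$. By (5), $S$ has multiplicity one in $\sum_ip_i^*H$. So its coefficient in $\sum_ip_i^*N$ is less than $1$. The other terms of (8) are integral, so this coefficient can be dropped.

Now restrict to the diagonal, and let the $t_j$ be the nonzero functions among the $\delta^*u_j$. The improved inequality (8) gives assertion 1, and (7) gives assertion 2. ∎

## 5. Purity, and the proof of Theorem B

For $n\ge1$ with $n\Gamma$ integral, put
$$R_n=\{b\in\mathbb C(X):\operatorname{div}_Xb\ge nD\},\qquad T_n=\{t\in\mathbb C(Y):\operatorname{div}t\ge n\,g^*D\text{ on }V\},$$
with $0$ included in both sets.

A nonzero $b\in R_n$ gives a section $b\omega^{-n}$ of degree $n$ whose divisor on $X$ is at least $n\Gamma$. By (2),
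$$\operatorname{ord}_E(b\omega^{-n})\le n+\operatorname{ord}_Eb-n\operatorname{ord}_E\Lambda.\tag{9}$$

Purity enters only through the next lemma.

**Lemma 5.1.** *Given finitely many elements $t_i\in T_{n_i}$, there is a $\mathbb C(X)$-linear map $\sigma:\mathbb C(Y)\to\mathbb C(X)$ with $\sigma(1)=1$ and $\sigma(t_i)\in R_{n_i}$ for all $i$.*

*Proof.* The inequality $\operatorname{div}t_i\ge n_if^*D$ holds on all of $f^{-1}(U)$, by the choice of $V$. So $t_i\cdot\mathcal O_U(n_iD)$ is a coherent subsheaf of $(f_*\mathcal O_Y)|_U$. Choose a coherent subsheaf $\mathcal F\subset f_*\mathcal O_Y$ that contains $\mathcal O_X$, and whose restriction to $U$ contains all these subsheaves.

By purity there is a retraction $\mathcal F\to\mathcal O_X$. Extend its generic fibre linearly to a map $\sigma$ on $\mathbb C(Y)$. Then $\sigma(t_i)\cdot\mathcal O_U(n_iD)\subset\mathcal O_U$. Since $X\setminus U$ has codimension at least two, $\sigma(t_i)\in R_{n_i}$. ∎

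**Proof of Theorem B.** By Lemma 2.2, $(Y,f^\flat\Gamma)$ is of CY type, so the constructions above apply. Since $X$ is affine, there is $c\in\mathbb C(X)^*$ with $\operatorname{div}c\ge C$ on $U$.

Take $k$ with $k\Gamma$ integral, and take $t_j$ as in Proposition 4.1. By (3), $ct_j\in T_k$. Apply Lemma 5.1 to these elements, and put $b_j=\sigma(ct_j)\in R_k$.

Let $E$ be a prime divisor with a centre on $X$, and let $x$ be the generic point of its centre on $X'$. Let $\varphi$ be a local equation of $k\Lambda-C$ at $x$. Then $c\varphi\in\sum_j\mathcal O_{X',x}\,ct_j$. Applying $\sigma$ gives $c\varphi\in\sum_j\mathcal O_{X',x}\,b_j$. So some $b_j$ has $\operatorname{ord}_Eb_j\le\operatorname{ord}_E(c\varphi)$, and (9) gives
$$\operatorname{ord}_E(b_j\omega^{-k})\le k+\operatorname{ord}_Ec-\operatorname{ord}_EC.\tag{10}$$
The last two terms do not depend on $k$.

By finite generation, there is $m$ with $m\Gamma$ integral such that the $m$-th Veronese subalgebra is generated over $\mathcal O(X)$ by sections $s_1,\dots,s_l$ of degree $m$. For $k=nm$, the left side of (10) is at least $n\min_i\operatorname{ord}_Es_i$. Letting $n\to\infty$ gives $\min_i\operatorname{ord}_Es_i\le m$. By Lemma 2.2, $(X,\Gamma)$ is of lc type.

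If $K_X+\Gamma$ is $\mathbb Q$-Cartier, then the algebra is finitely generated, and lc type implies that $(X,\Gamma)$ is lc. ∎

## 6. The fibre square, and the proof of Theorem A

Write $W=W_2$, $\Sigma=\Sigma_2$ and $h=h_2$. Put $V_2=p_1^{-1}(V)\cap p_2^{-1}(V)\subset Y_2$. This open set contains $\delta(V)$.

**Lemma 6.1.** *On $V_2$ we have $p_1^*H+p_2^*H-g_2^*B\le H_2$.*

*Proof.* Let $S$ be a prime divisor of $V_2$. If $S\not\subset g_2^{-1}(B)$, the inequality at $S$ follows from (5).

Suppose that $S\subset g_2^{-1}(B)$. Since $H|_V$ is smooth, the image under $p_i$ of the generic point of $S$ lies on exactly one component $P_i$ of $H$. Near that point, $g^*B=e_iP_i$ with $e_i\ge1$. Put $n_i=\operatorname{ord}_Sp_i^*P_i$. Then
$$e:=\operatorname{ord}_Sg_2^*B=n_1e_1=n_2e_2,$$
and we must show that $n_1+n_2-e\le1$.

If $e_1,e_2\ge2$, then $n_1+n_2-e\le0$.

Otherwise we may assume $e_1=1$. Then $g^*B=H$ is smooth and reduced at the point in question, so $B$ is smooth at its image, and (1) shows that $g$ is smooth there. By base change, the second projection of $Y'\times_{X'}Y'$ is smooth at the image of the generic point of $S$. Hence $n_2=1$, and $n_1+n_2-e=1$. ∎

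**Lemma 6.2.** *There are a boundary $\Theta\le\Sigma$ and a divisor $J\sim_{\mathbb Q}K_W+\Theta$ on $W$ such that*
$$J\ge\mu^*p_1^*M\ \text{ on }W,\qquad \mu_*J\le-g_2^*D\ \text{ on }V_2.\tag{11}$$

*Proof.* Put $J_0=N_2-h^*\Lambda$. By (6), $J_0\sim_{\mathbb Q}K_W+\Sigma$. Also $J_0\ge\mu^*p_1^*M$, since $N_2\ge\mu^*p_1^*N_0$. On $V_2$, Lemma 6.1 gives
$$\mu_*J_0+g_2^*D=(p_1^*H+p_2^*H-g_2^*B)-(p_1^*\Delta+p_2^*\Delta-g_2^*\Gamma)\le H_2 .$$
Take the positive part of this divisor on $V_2$, and let $\Xi$ be the closure of its strict transform in $W$. Then $0\le\Xi\le\Sigma$. Put $\Theta=\Sigma-\Xi$ and $J=J_0-\Xi$.

The second inequality in (11) holds by construction. The first needs checking only along the components of $\Xi$. There the coefficient of $J$ equals that of $-g_2^*D$, which is at least that of $p_1^*M$ by (3). ∎

**Proof of Theorem A.**

*Step 1: a semiample divisor dominating $-\Lambda$.* Pull back the functions of Proposition 4.1 by $p_1\mu$. By (11), for every $k$ we obtain nonzero functions $u$ on $W$ with
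$$\operatorname{div}u+kJ+h^*C\ge0.\tag{12}$$
So $J$ is pseudo-effective. Apply (M) to $(W,\Theta)$, and put $h'=h\rho$. We get
$$\rho^*J=\Pi+F,$$
where $F$ is effective and $q$-exceptional, $q_*\Pi$ is $\mathbb Q$-Cartier, and $\Pi=q^*q_*\Pi$ is semiample. We claim that
$$\Pi\ge-h'^*\Lambda.\tag{13}$$

Choose a Cartier divisor $C_0\ge q_*h'^*C$ on $W_0$. Pull (12) back to $W'$ and push it forward to $W_0$. This gives $\operatorname{div}u+kq_*\Pi+C_0\ge0$. Pulling back again, we get
$$\operatorname{div}u+k\Pi+q^*C_0\ge0\quad\text{on }W'.$$
Let $S$ be a prime divisor of $W'$. By Proposition 4.1(2), one of the functions $u$ satisfies $\operatorname{ord}_Su\le\operatorname{ord}_Sh'^*(k\Lambda-C)$. Therefore
$$k\operatorname{ord}_S(\Pi+h'^*\Lambda)+\operatorname{ord}_S(q^*C_0-h'^*C)\ge0 .$$
Letting $k\to\infty$ proves (13).

*Step 2: an identity on the fibre square.* Choose $m$ such that $m\Gamma$ is integral and $m\Pi$ is Cartier and base point free. Let $u_1,\dots,u_l\in\mathbb C(Y_2)$ be a basis of $H^0(W',m\Pi)$. By (13),
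$$\sum_ju_j\mathcal O_{W'}=\mathcal O_{W'}(m\Pi)\supset\mathcal O_{W'}(-m\,h'^*\Lambda).\tag{14}$$

Cover $X'$ by finitely many affine open sets $\operatorname{Spec}O_\alpha$ on which $m\Lambda$ has an equation $\varphi_\alpha$. We claim that the elements $u_j/\varphi_\alpha$ generate the unit ideal of the ring $O_\alpha[u_1/\varphi_\alpha,\dots,u_l/\varphi_\alpha]$.

If not, there is a valuation $w$ of $\mathbb C(Y_2)$ that is nonnegative on $O_\alpha$ and positive on every $u_j/\varphi_\alpha$. It has a centre $z$ on the projective variety $W'$, and $h'(z)\in\operatorname{Spec}O_\alpha$. By (14), $\varphi_\alpha\in\sum_ju_j\mathcal O_{W',z}$. So $w(\varphi_\alpha)\ge\min_jw(u_j)$, a contradiction.

Hence there are identities
$$1=\sum_{I\neq0}c_{\alpha,I}\,\frac{u^I}{\varphi_\alpha^{|I|}},\qquad c_{\alpha,I}\in O_\alpha,\tag{15}$$
where $I$ runs over a finite set of multi-indices.

*Step 3: descent to $X$.* Since $\Pi\le\rho^*J$, the second inequality in (11) gives $\operatorname{div}u_j\ge m\,g_2^*D$ on $V_2$. So the $u_j$ restrict to the diagonal, and $t_j:=\delta^*u_j\in T_m$. It follows that $t^I\in T_{m|I|}$.

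Apply Lemma 5.1 to the finitely many monomials $t^I$ that occur, and put $b_I=\sigma(t^I)\in R_{m|I|}$. Applying $\delta^*$ and then $\sigma$ to (15) gives
$$1=\sum_{I\ne0}c_{\alpha,I}\,\frac{b_I}{\varphi_\alpha^{|I|}}.$$

Let $E$ be any prime divisor over $X'$. The generic point of its centre lies in some $\operatorname{Spec}O_\alpha$. By the last identity, some $b_I$ is nonzero and satisfies $\operatorname{ord}_Eb_I\le m|I|\operatorname{ord}_E\Lambda$. By (9), the section $s_I=b_I\omega^{-m|I|}$ then satisfies $\operatorname{ord}_Es_I\le m|I|$.

Raise the finitely many nonzero $s_I$ to powers having a common degree $n$. By Lemma 2.1, a general linear combination $s$ of these powers is lc. It also satisfies $\operatorname{div}_Xs\ge n\Gamma$. So $(X,\Gamma)$ is of CY type. ∎

## 7. Reductive quotients: proof of Theorem C

This section is independent of Sections 3–6. We make the action free in codimension one, show that the resulting quotient is of CY type, and apply (S). Put $X=Y/\!/G$.

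*Step 1: a free action.* Embed $G\subset SL_{n-1}\subset SL_n$. Then $G$ contains no nontrivial scalar, so $\mathbb G=G\times\mathbb G_m$ is a closed subgroup of $GL_n$. Let $\mathbb G$ act on
$$\hat Y=Y\times\operatorname{Mat}_{n\times(n+1)}$$
through $G$ on the first factor and by left multiplication on the second.

Grade $\mathcal O(\hat Y)^G$ by degree in the matrix entries, and put $Z=\operatorname{Proj}\mathcal O(\hat Y)^G$. This is a normal variety, projective over $X$. It is the good quotient $\pi:\hat Y^{ss}\to Z$ of the semistable locus by $\mathbb G$.

Let $\hat Y^\circ$ be the locus where the matrix has rank $n$. Its complement has codimension two. It is covered by the nonvanishing loci of the maximal minors, which are $G$-invariant. So $\hat Y^\circ\subset\hat Y^{ss}$, and $\hat Y^\circ$ is a $\mathbb G$-torsor over an open subset $Z^\circ\subset Z$.

Invariant functions extend across $\hat Y\setminus\hat Y^\circ$, by normality. It follows that $Z\setminus Z^\circ$ has codimension at least two, and that $H^0(Z,\mathcal O_Z)=\mathcal O(X)$. Thus $Z\to X$ is surjective with connected fibres. By (S), it suffices to prove that $Z$ is of CY type.

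*Step 2: invariant sections.* Let $\xi$ be the wedge product of the vector fields given by a basis of $\operatorname{Lie}\mathbb G$. On the smooth locus of $\hat Y^\circ$, contraction with $\xi$ is an isomorphism $\omega_{\hat Y}\cong\pi^*\omega_Z$. It is equivariant up to the character $\det\operatorname{Ad}$, which has finite order because $\mathbb G$ is reductive. For $m$ divisible by this order, we get
$$H^0(Z,-mK_Z)=H^0(\hat Y,-mK_{\hat Y})^{\mathbb G}.$$

The affine variety $\hat Y$ is of lc type. By Lemma 2.2 there is an lc section $s\in H^0(\hat Y,-mK_{\hat Y})$ for some such $m$. Let $\mathcal V$ be the finite-dimensional representation spanned by the translates of $s$. Choose finitely many homogeneous generators of $(\operatorname{Sym}\mathcal V)^{\mathbb G}$, of degrees $j_i>0$. Multiplication of sections sends them to elements $b_i\in H^0(Z,-j_imK_Z)$.

After passing to a common degree, Lemma 2.1 reduces the theorem to the following claim.

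**Claim.** *For every prime divisor $E$ on a smooth projective model $Z'$ of $Z$, some nonzero $b_i$ satisfies $\operatorname{ord}_Eb_i\le j_im$.*

*Step 3: an invariant divisor.* Suppose that the claim fails for $E$. Let $(O,\mathfrak m)$ be the local ring of $Z'$ at the generic point of $E$, and let $\eta$ generate $\omega_{Z'}(E)$ there. Let $\hat\eta$ be the rational top form on $\hat Y$ with $\iota_\xi\hat\eta=\pi^*\eta$. Define an equivariant linear map
$$u:\mathcal V\to\mathbb C(\hat Y),\qquad u(s')=s'\hat\eta^{\,m}.$$

By our assumption, the induced map on $\operatorname{Sym}\mathcal V$ sends every homogeneous invariant of positive degree into $\mathfrak m$. So the Reynolds operator of the ring $O[u(\mathcal V)]$ maps the ideal generated by $\mathfrak m$ and $u(\mathcal V)$ into $\mathfrak m$. That ideal is therefore proper. Choose a valuation of $\mathbb C(\hat Y)$ that is nonnegative on $O$ and positive on $\mathfrak m$ and on $u(\mathcal V)$.

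Take an equivariant projective model of $\hat Y$ on which the rational maps to $Z'$ and, via $u$, to $\mathbb P(\mathbb C\oplus\mathcal V^*)$ are morphisms. The preimage of $E\times\{u=0\}$ is a proper closed invariant subset. It dominates $E$, because it contains the centre of our valuation.

Blow up this subset and normalize. We obtain a prime divisor $P$ that dominates $E$ and satisfies $\operatorname{ord}_Pu(s)>0$. It is invariant under the identity component of $\mathbb G$.

*Step 4: a contradiction.* Work at the generic point of $P$. Let $\zeta$ be a top form with exactly a simple pole along $P$, and write $\zeta=\psi\hat\eta$. The vector fields of the action are tangent to $P$, so $\iota_\xi\zeta=\psi\,\pi^*\eta$ is a logarithmic form along $P$.

The form $\pi^*\eta$ is itself logarithmic along $P$. Its residue is the pullback of $\operatorname{Res}_E\eta$ multiplied by the ramification index, and this is nonzero because $P$ dominates $E$. Hence $\operatorname{ord}_P\psi\ge0$, and
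$$\operatorname{ord}_Ps-m=\operatorname{ord}_P(s\zeta^m)=\operatorname{ord}_P(\psi^mu(s))>0 .$$
This contradicts the fact that $s$ is lc. The claim and Theorem C follow. ∎
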